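\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Exact Squashed Entanglement \\ of Bosonic Gaussian Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the squashed entanglement of every one-mode Bosonic Gaussian
channel, with no restriction on the squashing system. It is given by an
explicit formula in the gain and the noise; for additive classical noise of
variance $m\leq 1$ it equals $-\ln\sin(\pi m/2)$. In Sec. 2, 3 we turn the
optimization over quantum side information into an extremal problem for
analytic matrix functions. In Sec. 4 we solve this problem for one mode,
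obtaining also the sharp lower bound on the squashed entanglement of a two-mode
state in terms of its EPR variance. In Sec. 5 we solve it for nondegenerate
quantum-limited channels and for classical noise in any number of modes. We
also show that the squashed entanglement of a Gaussian channel is finite
exactly when its Choi-Jamiolkowski form is bounded.
\end{abstract}

\section{Introduction}

The Choi-Jamiolkowski (CJ) form of a Bosonic Gaussian channel is a Gaussian
function of the EPR variables of the input and the output \cite{cj}. It is
known when this form is bounded \cite{cj} and when it is separable \cite{eb}.
In this paper we compute how entangled it is, in the sense of the squashed
entanglement \cite{cw}. For a channel this quantity is additive and bounds the
two-way assisted quantum and private capacities \cite{tgw}, but its definition
involves an infimum over all quantum systems. Particular choices of the system
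give upper bounds \cite{tgw}, \cite{gew}, \cite{dsw}. De Palma \cite{dp}
found the exact value for the quantum-limited one-mode attenuator and
amplifier, and pointed to the problem of finding it for all Gaussian channels.
Falco and De Palma \cite{fdp} gave lower bounds for quantum-limited multimode
channels and conjectured that Gaussian squashing is optimal. The recent
determination of the entanglement cost \cite{ad}, \cite{ga} concerns
ensembles, i.e. classical side information, and gives only an upper bound
here.

Our main result, Theorem 1 in Sec. 4, is a formula valid for all one-mode
channels, including attenuators and amplifiers with thermal noise. The optimal
squashing that we find is a limit in which the number of modes grows without
bound. Theorem 2 in Sec. 5 gives the exact value for nondegenerate
quantum-limited channels with any number of modes. Both rest on a reduction to
matrix functions, prepared in Sec. 2 and carried out in Sec. 3. The reduction
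uses the rotation of two independent systems, as in \cite{gn}, and
monotonicity along a flow, as in the proofs of the Brascamp-Lieb inequality
\cite{bcct} and of the conditional entropy power inequality \cite{dt}. The
two-way capacities themselves are not determined here.

\section{Residual forms}

Let $X$ be a Bosonic system with the row vector of canonical variables
$R=[q_1,p_1,\dots]$, where
\[
[R_j,R_l]=J_{jl},\qquad J=i\Delta,\qquad
\Delta=\mathrm{diag}\begin{bmatrix}0&1\\-1&0\end{bmatrix}.
\]
Thus $J=J^*=J^{-1}=-\bar J$. States of Bosonic systems have finite second
moments, and zero mean unless they are displaced explicitly. The covariance
matrix is $V_{jl}=\langle R_jR_l+R_lR_j\rangle$, so that $V=I$ for the vacuum.
The letters $E,F$ denote systems with arbitrary separable Hilbert spaces.

We use the following properties of the conditional entropy
$H(X|E)=H(X)-I(X:E)$, see \cite{kuz}, \cite{sh}, \cite{win}. It is additive,
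concave, obeys the chain rule, and does not increase when $E$ is enlarged. For
a pure state of $XEF$ one has $H(X|E)=-H(X|F)$. It is uniformly continuous in
the trace norm, independently of $E$, on states with bounded second moments of
$X$. For $X=AB$ put $I(A:B|E)=H(A|E)+H(B|E)-H(AB|E)$; for a pure state of
$ABEF$ this equals $I(A:B|F)$. The squashed entanglement is
\[
\Esq(\rho_{AB})=\tfrac12\inf I(A:B|E),
\]
the infimum being over all extensions $\rho_{ABE}$.

Given a state and $|t|<1$, introduce the inner product of operators
\[
\langle S,T\rangle_t=(1+t)\langle S^*T\rangle+(1-t)\langle TS^*\rangle .
\]
For a complex column vector $v$ we have $\|Rv\|_t^2=v^*(V+tJ)v$.

\begin{definition}
The residual form of $X$ given $E$ is the Hermitian matrix function
$M_{X|E}(t)$, $|t|<1$, defined by
\[
v^*M_{X|E}(t)v=\inf\{\|Rv-T\|_t^2:\ T\in\mathfrak B(\mathcal H_E)\}.
\]
\end{definition}

Canonical variables are limits of bounded operators in this norm, so those of
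the conditioning system may also be used in $T$. In particular,
\begin{equation}
M_{A|BE}\leq M_{AB|E}/B, \label{schur}
\end{equation}
where $M/B=M_A-M_{AB}M_B^{-1}M_{BA}$ is the Schur complement.

\begin{definition}
$\mathcal M(V)$ is the convex set of the functions
\begin{equation}
M(t)=V+tJ-\int_{[-1,1]}\frac{\nu(d\lambda)}{1+\lambda t} \label{rep}
\end{equation}
which are positive semidefinite for $|t|<1$. Here $\nu$ is a positive matrix
measure with $\overline{\nu(d\lambda)}=\nu(-d\lambda)$.
\end{definition}

Since $\nu([-1,1])\leq V$, this set is compact for pointwise convergence. Put
\[
h(M)=\frac14\int_{-1}^1\ln\det\Big(\frac e2M(t)\Big)dt,\qquad
M^\vee(t)=(1-t^2)JM(-t)^{-1}J .
\]
The map $M\mapsto M^\vee$ is an order-reversing involution, and
$h(M^\vee)=-h(M)$. The entropy of a Gaussian state is $h(V+tJ)$, because for a
symplectic eigenvalue $n$
\[
\frac14\int_{-1}^1\ln\frac{e^2(n^2-t^2)}4\,dt
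=\frac{n+1}2\ln\frac{n+1}2-\frac{n-1}2\ln\frac{n-1}2 ;
\]
cf. the integral representations reviewed in \cite{rub}.

\begin{lemma}
(a) $M_{X|E}\in\mathcal M(V)$.

(b) If $XE$ is in a Gaussian state, then $M_{X|E}=(V_{XE}+tJ)/E$ and
$H(X|E)=h(M_{X|E})$.

(c) Every $M\in\mathcal M(V)$ is a uniform limit of residual forms
$M_n\geq M$ of Gaussian states with $V_X=V$ and finitely many modes in $E$.
\end{lemma}

\textit{Proof.} (a) On the Hilbert space obtained from
$\mathfrak B(\mathcal H_E)$ and $\langle\cdot,\cdot\rangle_0$ we have
$\langle S,T\rangle_t=\langle S,(I+t\Lambda)T\rangle_0$, where $\Lambda$ is a
selfadjoint contraction. As $T$ commutes with $R$, the product
$\langle T,Rv\rangle_t$ does not depend on $t$. It equals
$\langle T,b(v)\rangle_0$ with $b$ linear. Hence
\[
v^*M_{X|E}(t)v=v^*(V+tJ)v-\langle b(v),(I+t\Lambda)^{-1}b(v)\rangle_0 ,
\]
and the spectral theorem gives (\ref{rep}). The identity
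$\|T^*\|_t=\|T\|_{-t}$ gives $\overline{M(t)}=M(-t)$, so $\nu$ can be
symmetrized.

(b) For a Gaussian state, a Weyl operator $W(z)=e^{iR_Ez}$ and a linear
combination $Q$ of canonical variables,
$\langle Q,W(z)\rangle_t=i\langle W(z)\rangle\langle Q,R_Ez\rangle_t$. So the
error of the best linear estimate is orthogonal to all Weyl operators of $E$,
and hence to $\mathfrak B(\mathcal H_E)$. This gives the Schur complement. The
entropy formula follows from $H(X|E)=H(XE)-H(E)$.

(c) Positivity of $M$ implies $\int(1-|\lambda|)^{-1}d\nu<\infty$. Discard the
mass in $|\lambda|>1-\varepsilon$. Move the rest symmetrically, by at most
$\varepsilon^2$, to finitely many points of $(-1,1)\setminus\{0\}$, and
multiply it by $1-\varepsilon$. This can only increase $M$, and the change
tends to zero uniformly. The new measure is a sum of pairs of atoms, $bb^*$ at
$\lambda>0$ and $\bar bb^{T}$ at $-\lambda$. For each pair take one mode with
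covariance $\lambda^{-1}I$ and with cross covariance
$\lambda^{-1/2}(be^*+\bar be^{T})$ to $X$, where $e$ is the unit vector with
$Je=e$. Then $(V_{XE}+tJ)/E$ is the new function. It is positive semidefinite,
so $V_{XE}\pm J\geq0$ and $V_{XE}$ is the covariance matrix of a state.
$\square$

Expectations of commutators with $R$ are understood in the sense of forms.

\begin{lemma}
For a pure state of $XEF$ and any vector $u$,
\begin{equation}
\sup_{T\in\mathfrak B(\mathcal H_{XF})}
\big\{2\re\langle[(Ru)^*,T]\rangle-\|T\|_t^2\big\}
=\frac{u^*M_{X|E}(-t)u}{1-t^2}\geq u^*JM_{X|F}(t)^{-1}Ju. \label{dual}
\end{equation}
Thus $M_{X|E}\geq M_{X|F}^\vee$. For Gaussian states equality holds.
\end{lemma}

\textit{Proof.} Write the state as $\sum_i\sqrt{p_i}|i\rangle_{XF}|i\rangle_E$.
Complete the first basis, putting $p_i=0$ for the new vectors, and let
$Q_{ij}=\langle i|Ru|j\rangle$. Sums are over $p_i+p_j>0$. We have
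\[
\langle[(Ru)^*,T]\rangle=\sum(p_j-p_i)\bar Q_{ij}T_{ij},\quad
\|T\|_t^2=\sum[(1+t)p_j+(1-t)p_i]|T_{ij}|^2 .
\]
So the supremum equals
\[
\Sigma=\sum\frac{(p_i-p_j)^2|Q_{ij}|^2}{(1+t)p_j+(1-t)p_i}.
\]
In the residual form it suffices to use operators $Y$ on the support of
$\rho_E$. With $y_{ij}=\langle j|Y|i\rangle$,
\[
\|Ru-Y\|_{-t}^2=\sum\Big[(1-t)|Q_{ij}\sqrt{p_j}-y_{ij}\sqrt{p_i}|^2
+(1+t)|Q_{ij}\sqrt{p_i}-y_{ij}\sqrt{p_j}|^2\Big].
\]
Termwise minimization gives $(1-t^2)\Sigma$; when $p_ip_j=0$ the minimum is at
$y_{ij}=0$. Both extrema are approached by finite matrices. This proves the
equality in (\ref{dual}).

The inequality, together with invertibility of $M_{X|F}$, follows by taking
$T=Rv-Y$ with $Y$ acting on $F$, for which $\langle[(Ru)^*,T]\rangle=u^*Jv$.
For Gaussian states $h(M_{X|E})=-h(M_{X|F})=h(M_{X|F}^\vee)$ by Lemma 1(b),
which forces equality. $\square$

Lemmas 1(c) and 2 show that $\mathcal M(V)$ is invariant under
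$M\mapsto M^\vee$, and that its elements satisfy
\begin{equation}
c(1-t^2)I\leq(V+tJ)^\vee\leq M(t)\leq V+tJ \label{bounds}
\end{equation}
with $c=c(V)>0$. These bounds justify dominated convergence in $h$.

Let $\rho_\zeta$ be the state $\rho_{XE}$ displaced by $R\to R+\zeta$. Adding
noise $\tau$ means passing to $\rho^\tau=\mathbb E\rho_\zeta$, where $\zeta$ is
Gaussian with $\mathbb E\zeta\zeta^T=\tau I/2$. This adds $\tau I$ to both $V$
and $M_{X|E}$. Gaussian integration by parts gives, for bounded $T$,
\begin{equation}
\mathbb E\,(u^*\zeta)\Tr\rho_\zeta T=\frac\tau2\,\Tr\rho^\tau[(RJu)^*,T].
\label{parts}
\end{equation}

\begin{lemma}
For any state of $XE$ one has $H(X|E)\leq h(M_{X|E})$.
\end{lemma}

\textit{Proof.} Put $M=M_{X|E}$, and let $\varphi(\tau)$ be $H(X|E)$ in the
state $\rho^\tau$. Let $D$ be the relative entropy, and let $\omega$ be the
product of a thermal state and $\rho_E$. Donald's identity
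$\mathbb ED(\rho_\zeta\|\omega)=\mathbb ED(\rho_\zeta\|\rho^\tau)
+D(\rho^\tau\|\omega)$ gives (cf. \cite{dt})
\[
\varphi(\tau)-\varphi(0)=\mathbb ED(\rho_\zeta\|\rho^\tau).
\]
For states $\rho,\sigma$ with eigenvalues $p_i,q_j$ and eigenvectors
$e_i,f_j$, Taylor's formula for $x\ln x$ gives (cf. \cite{lr})
\[
D(\rho\|\sigma)=\int_{-1}^1\frac{1-t}4\,\chi_t\,dt,\qquad
\chi_t=\sum_{ij}\frac{2|\langle e_i|\rho-\sigma|f_j\rangle|^2}
{(1+t)p_i+(1-t)q_j}.
\]
Completing squares, we get for any bounded $T$
\[
\chi_t\geq2\re\Tr(\rho-\sigma)T-\tfrac{1+t}2\Tr\rho T^*T
-\tfrac{1-t}2\Tr\sigma TT^* .
\]
Apply this to the pair $\rho_\zeta,\rho^\tau$ with $T=2\sum_j\zeta_jT_j$. By
(\ref{parts}),
\[
\liminf_{\tau\to0}\tau^{-1}\mathbb E\chi_t\geq
\sum_j\big\{2\re\langle[(RJ)_j^*,T_j]\rangle-\|T_j\|_t^2\big\}.
\]
By (\ref{dual}), the supremum of the right side over the $T_j$ is at least
$\Tr M(t)^{-1}$, which is even in $t$. Now use Fatou's lemma, and repeat the
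argument with $\rho^\tau$ in place of $\rho$. The lower right derivative of
$\varphi$ at $\tau$ is then at least
\[
\frac14\int_{-1}^1\Tr(M(t)+\tau I)^{-1}dt=\frac d{d\tau}h(M+\tau I).
\]
As $\varphi$ is nondecreasing,
$\varphi(0)-h(M)\leq\varphi(\tau)-h(M+\tau I)$. Finally
$\varphi(\tau)\leq H(\rho^\tau_X)\leq h(V+\tau I+tJ)$, and
$h(V+\tau I+tJ)-h(M+\tau I)\to0$ as $\tau\to\infty$. $\square$

\section{Reduction to matrix functions}

For $X=AB$ put
\[
\phi(M)=\ln\frac{\det M_A\det M_B}{\det M}\geq0,\qquad
\mathcal I(M)=\frac14\int_{-1}^1\phi(M(t))dt,
\]
and $\mathcal E(V)=\frac12\inf\{\mathcal I(M):M\in\mathcal M(V)\}$. The
function $\mathcal E$ is lower semicontinuous, by weak compactness of the
measures $\nu$ and Fatou's lemma. Put also $g(M)=h(M/B)=h(M)-h(M_B)$. This
functional is concave and increasing in $M$. Since $M^\vee/B=(M_A)^\vee$,
\begin{equation}
\mathcal I(M)=-g(M)-g(M^\vee). \label{gg}
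\end{equation}
For a pure state of $ABEF$ we have $I(A:B|E)=-H(A|BE)-H(A|BF)$. So Lemma 3 and
(\ref{schur}) give
\begin{equation}
I(A:B|E)\geq-g(M_{X|E})-g(M_{X|F}). \label{low}
\end{equation}

\begin{proposition}
If $\rho_{AB}$ has covariance matrix $V$, then $\Esq(\rho_{AB})\geq\mathcal
E(V)$. For a Gaussian state equality holds.
\end{proposition}

\textit{Proof.} For a Gaussian state the inequality $\leq$ follows from Lemma
1(b),(c). We prove $\geq$ for any state.

\textit{Step 1: regularization.} Take an extension $\rho_{XF}$ and add noise
$\delta>0$. The noise acts independently on $A$ and $B$, so $I(A:B|F)$ does not
increase. Let $\psi$ be a purification of the new state on $XEF$; its
covariance matrix is $V'=V+\delta I$. By (\ref{parts}) and the Schwarz
inequality, $|\langle[(Ru)^*,T]\rangle|^2\leq\delta^{-1}|u|^2\|T\|_t^2$. So by
(\ref{dual}), $M_{X|E}$ belongs to the convex set
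\[
\mathcal C=\{M\in\mathcal M(V'):\ M(t)\leq\delta^{-1}(1-t^2)I\}.
\]
Put $\iota=\inf_{\mathcal C}\mathcal I\geq2\mathcal E(V')$. By lower
semicontinuity it suffices to prove $I(A:B|F)_\psi\geq\iota$. Below $c_1,c_2$
depend only on $V'$ and $\delta$.

\textit{Step 2: an almost optimal Gaussian state.} For $M\in\mathcal C$,
approximate $M^\vee$ from above by Lemma 1(c) and take Gaussian purifications.
By Lemma 2 their residual forms given the purifying system lie in $\mathcal C$
and converge to $M$. So for $0<\eta<1$ there is a pure Gaussian state $\gamma$
of $GE'F'$, where $G=A'B'$ is a copy of $X$, such that
\[
L=M_{G|E'}\in\mathcal C,\qquad\mathcal I(L)\leq\iota+\eta^2 .
\]
Put $N=M_{G|F'}=L^\vee\geq\delta I$. By (\ref{bounds}), the matrices
$M(t)/(1-t^2)$, $M\in\mathcal C$, are bounded together with their inverses.
Hence the second derivative of $\mathcal I$ along segments in $\mathcal C$ is
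at most $c_1$. Comparing $\mathcal I(L+\eta(M-L))$ with $\iota$, we obtain for
the directional derivative
\begin{equation}
\mathcal I'(L)[M-L]\geq-c_2\eta,\qquad M\in\mathcal C. \label{kkt}
\end{equation}

\textit{Step 3: a small rotation.} Apply to $\psi\otimes\gamma$ the beam
splitter $U_\theta=\exp(\theta\sum_{jl}R_{X,j}J_{jl}R_{G,l})$. Its outputs
$X_\theta=A_\theta B_\theta$ and $G_\theta=A'_\theta B'_\theta$ have the
canonical variables $R_X\cos\theta+R_G\sin\theta$ and
$R_G\cos\theta-R_X\sin\theta$. We claim that
\begin{equation}
\limsup_{\theta\to0}\theta^{-2}
\big[I(A_\theta:B_\theta|FF')-I(A:B|F)\big]\leq c_2\eta. \label{step}
\end{equation}
The unitary is local with respect to $AA':BB'$. So the chain rule and
monotonicity of conditional entropy give
\begin{equation}
I(A:B|F)+\mathcal I(L)\geq I(A_\theta:B_\theta|FF')
+I(A'_\theta:B'_\theta|X_\theta FF'). \label{chain}
\end{equation}
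We bound the last term by (\ref{low}), using the two forms
$L_\theta=M_{G_\theta|EE'}$ and $N_\theta=M_{G_\theta|X_\theta FF'}$. Put
$M=M_{X|E}$. Adding estimates of $R_G$ and $R_X$ gives
\begin{equation}
L_\theta\leq L+(M-L)\sin^2\theta,\qquad
N_\theta\leq N+(V'+tJ)\sin^2\theta. \label{crude}
\end{equation}

We need a sharper bound for $N_\theta$. Fix $t$ and $v$. Let $Q=R_Gv-R_{F'}v'$
be the error of the optimal estimate in $\gamma$, so that
$\langle Q,R_Gy\rangle_t=v^*Ny$ for all $y$. For
$T\in\mathfrak B(\mathcal H_{XF})$ put $T_\theta=U_\theta^*TU_\theta$, an
operator of the system $X_\theta F$. Since
$R_{G_\theta}\cos\theta=R_G-R_{X_\theta}\sin\theta$,
\[
v^*N_\theta v\leq\|Q-T_\theta\sin\theta\|_t^2/\cos^2\theta .
\]
The vector $\psi\otimes\gamma$ and its images under $Q$ and $Q^*$ are in the
domain of the generator of $U_\theta$. Differentiation therefore gives
\[
\langle Q,T_\theta\rangle_t=\theta\,\langle[(R_Xu)^*,T]\rangle_\psi+o(\theta),
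\qquad u=JNv .
\]
Also $\|T_\theta\|_t\to\|T\|_t$. Optimizing over $T$ by (\ref{dual}), we find
\begin{equation}
\limsup_{\theta\to0}\theta^{-2}v^*(N_\theta-N)v\leq v^*\dot Nv,\qquad
\dot N=N-N(M^\vee)^{-1}N. \label{fine}
\end{equation}
The matrix $(M^\vee)^{-1}$ is linear in $M$, so $\dot N$ is the derivative of
$(L+s(M-L))^\vee$ at $s=0$.

By concavity, $g(N_\theta)-g(N)\leq\frac14\int\Tr P(N_\theta-N)dt$, where
$P=N^{-1}-0\oplus N_B^{-1}$ is positive semidefinite and bounded. The second
bound in (\ref{crude}) permits the use of Fatou's lemma together with
(\ref{fine}). For $g(L_\theta)$ use concavity and the first bound in
(\ref{crude}). By (\ref{gg}) and (\ref{low}),
\begin{align*}
\liminf_{\theta\to0}\theta^{-2}
\big[I(A'_\theta:B'_\theta|X_\theta FF')-\mathcal I(L)\big]
&\geq-g'(L)[M-L]-g'(N)[\dot N]\\
&=\mathcal I'(L)[M-L].
\end{align*}
With (\ref{kkt}) and (\ref{chain}) this proves (\ref{step}).

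\textit{Step 4: the flow.} Put $f(\tau)=I(A_\theta:B_\theta|FF')$, where
$e^{-\tau}=\cos^2\theta$. This function is continuous. For every $\theta$ the
system $X_\theta$ has covariance $V'$. Its residual form given $EE'G_\theta$ is
at most $M\cos^2\theta+L\sin^2\theta$, so it lies in $\mathcal C$. Hence Step 3
applies to the rotated state and a fresh copy of $\gamma$.

Two successive rotations with independent copies of $\gamma$ amount to one
rotation with the sum of the parameters $\tau$. Indeed, $\gamma\otimes\gamma$
is invariant under a simultaneous rotation of the two copies of $G$ and of
$F'$, and after such a rotation one copy of $F'$ decouples. So (\ref{step})
bounds the upper right derivative of $f$ at every point, and
$f(\tau)\leq f(0)+c_2\eta\tau$.

The norm $\|(U_\theta-U_{\pi/2})\psi\otimes\gamma\|$ is at most
$|\theta-\pi/2|$ times a constant depending only on $V'$. By uniform continuity
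of conditional entropy, $f(\tau)\to\mathcal I(L)\geq\iota$ as $\tau\to\infty$,
uniformly in $\gamma$. Letting $\eta\to0$ and then $\tau\to\infty$ gives
$f(0)\geq\iota$. $\square$

Now let $\Phi$ be a Gaussian channel. In terms of the Weyl operators,
\[
\Phi^*(W(z))=W(Kz)\exp\big(-\tfrac12z^T\mu z\big),\qquad
\mu\geq\pm\tfrac i2\Delta_K,\quad\Delta_K=\Delta-K^T\Delta K .
\]
Its squashed entanglement $\Esq(\Phi)$ is the supremum of
$\Esq((\mathrm{Id}\otimes\Phi)(\psi))$ over purifications $\psi$ of input
states of finite energy. Let $A$ be a reference copy of the input, $B$ the
output, and $R_A^\top=[q_1,-p_1,\dots]$. The CJ form of $\Phi$ is a function of
the EPR variables \cite{cj}
\[
R_{BA}=R_B-R_A^\top K=Rw,
\]
where $w$ is a real matrix with $w^TJw=i\Delta_K$. Put
\[
\mathcal E_K(\mu)=\inf\{\mathcal E(V):\ V\pm J\geq0,\ w^TVw\leq2\mu\}.
\]

\begin{proposition}
For every $\varepsilon>0$,
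$\ \mathcal E_K(\mu+\varepsilon I)\leq\Esq(\Phi)\leq\mathcal E_K(\mu)$.
\end{proposition}

\textit{Proof.} Send through $\Phi$ halves of two-mode squeezed vacua whose
marginal covariance is $nI$. The output has
$w^TVw=2\mu+2(n-\sqrt{n^2-1})K^TK$. For large $n$, Proposition 1 gives the
first inequality.

Conversely, let a Gaussian state $\rho_{AB}$ have $w^TVw\leq2\mu$, and use it
for teleportation with gain $K$ \cite{bk}. That is, measure the commuting
variables $\zeta=R_{\mathrm{in}}-R_A^\top$ and displace $B$ by $\zeta K$. The
output variables are $R_{\mathrm{in}}K+R_{BA}$, so after adding classical noise
on $B$ this implements $\Phi$. Local operations and classical communication do
not increase $\Esq$ \cite{cw}, \cite{sh}. (The outcome $\zeta$ is adjoined to
the conditioning system. Finer and finer discretizations of it suffice, since
the conditional entropies of $B$ converge under refinement.) Hence
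$\Esq(\Phi)\leq\Esq(\rho_{AB})=\mathcal E(V)$. $\square$

To construct elements of $\mathcal M(V)$ we use the functions
\begin{equation}
\ell_\lambda(t)=\frac{1-t^2}{1+\lambda t}
=\frac1{\lambda^2}-\frac t\lambda-\frac{1-\lambda^2}{\lambda^2(1+\lambda t)}.
\label{kernel}
\end{equation}
Let $\varrho$ be a positive matrix measure on $[-1,1]$ which vanishes near $0$
and has the same symmetry as $\nu$. If $-\int\lambda^{-1}d\varrho=J$, then
$\int\ell_\lambda d\varrho\in\mathcal M(V)$ with $V=\int\lambda^{-2}d\varrho$.

\section{One-mode channels}

Let $k>0$ and $|1-k^2|\leq2m\leq1+k^2$. Define $\vartheta\in[0,\pi]$ by
\begin{equation}
k^2\vartheta+(1-k^2)\arg(1+k^2e^{i\vartheta})=\frac\pi2(1+k^2-2m),
\label{angle}
\end{equation}
the second term being absent for $k=1$. The left side has derivative
$k^2(1+k^2)(1+\cos\vartheta)/|1+k^2e^{i\vartheta}|^2$ and increases from $0$ to
$\pi\min\{1,k^2\}$. So $\vartheta$ is unique and continuous in $m$. Put
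\begin{equation}
S(k,m)=\ln\frac{1+k^2}{|1+k^2e^{i\vartheta}|}. \label{S}
\end{equation}

\begin{theorem}
Let $\Phi$ be a one-mode Gaussian channel and $m=\sqrt{\det\mu}$. If
$\det K\leq0$ or $2m\geq1+\det K$, then $\Esq(\Phi)=0$. Otherwise
\[
\Esq(\Phi)=S\big(\sqrt{\det K},m\big).
\]
\end{theorem}

The lower bound comes from an inequality for arbitrary states, which the
theorem shows to be sharp.

\begin{proposition}
Let $|1-k^2|<2m<1+k^2$. If a two-mode state with covariance matrix $V$ has
\[
\mathrm{Var}(q_B-kq_A)+\mathrm{Var}(p_B+kp_A)\leq2m,
\]
then its squashed entanglement is at least $\mathcal E(V)\geq S(k,m)$.
\end{proposition}

We first describe the extremal function. Assume $|1-k^2|<2m<1+k^2$ and put
$\beta=\arg(1+k^2e^{i\vartheta})$, $\alpha=\vartheta-\beta$. These are the
angles opposite to the sides $k^2$ and $1$ in the triangle with sides
$k^2,1,|1+k^2e^{i\vartheta}|$. Thus $\sin\beta=k^2\sin\alpha$. Put
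\[
\xi_1=1-\frac{2\alpha}\pi,\quad\xi_2=1-\frac{2\beta}\pi,\quad
C=\frac{\cos\frac{\alpha-\beta}2}{\cos\frac{\alpha+\beta}2},\quad
r=\frac{k\sin\alpha}{\cos\frac{\alpha-\beta}2}.
\]
Then $|\xi_j|<1$ and $\xi_1+\xi_2>0$. Equation (\ref{angle}) reads
$k^2\xi_1+\xi_2=2m$. The law of sines gives $C=e^{S(k,m)}$, and
$1-r^2=C^{-2}$. Define
\[
z_0(x)=C\,D(x)\begin{bmatrix}1&r\\r&1\end{bmatrix}D(x),\qquad
D(x)=\mathrm{diag}\,(e^{\xi_1x/2},e^{-\xi_2x/2}).
\]
Let $x_0=i\pi/2$, $J_0=\mathrm{diag}(1,-1)$, $u=(1,k)^T$ and $v=(k,-1)^T$, so
that $u^Tv=0$. The addition formulas give
\begin{equation}
z_0(x_0)=iJ_0+\kappa uu^T,\qquad
\kappa=\frac{e^{i(\beta-\alpha)/2}\sin\alpha}{\cos\frac{\alpha+\beta}2},\qquad
\re\kappa>0. \label{z0}
\end{equation}
In particular $z_0(x_0)v=iJ_0v$, and therefore
\begin{equation}
v^Tz_0'(x_0)v=i(k^2\xi_1+\xi_2)=2im. \label{z1}
\end{equation}
For $|\xi|<1$ and $|\im x|<\pi/2$ we have the classical integrals
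\begin{equation}
\int\frac{e^{\xi y}dy}{\cosh(x-y)}=\frac{\pi e^{\xi x}}{\cos\frac{\pi\xi}2},
\qquad\mathrm{p.v.}\int\frac{e^{\xi y}dy}{\sinh y}=\pi\tan\frac{\pi\xi}2 .
\label{ints}
\end{equation}
The first one, applied to each entry, gives
\begin{equation}
z_0(x)=\int\frac{\varrho_0(y)dy}{\cosh(x-y)},\qquad
\varrho_0(y)=\frac{\re\kappa}\pi D(y)uu^TD(y)\geq0. \label{mix}
\end{equation}
The vectors $D(y)u$ are not all parallel. So the Hermitian part of $z_0$
satisfies, with some $c>0$,
\begin{equation}
\re z_0(x)\geq c\,e^{-|\re x|}\cos(\im x)\,I,\qquad|\im x|<\pi/2. \label{acc}
\end{equation}

Let $a,b$ be the annihilation operators of $A,B$. We use the orthonormal basis
of $\mathbb C^4$ corresponding to $a^*,b,a,b^*$. In it $J=J_0\oplus(-J_0)$, and
complex conjugation exchanges the two blocks. For a real basis vector order as
above, the first block $V_1$ of $V$ satisfies
\[
v^TV_1v=\|ka^*-b\|_0^2=\mathrm{Var}(q_B-kq_A)+\mathrm{Var}(p_B+kp_A).
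\]
Substitute $t=\tanh x$ and $Z(x)=M(t)\cosh x$. Then
\[
\mathcal I=\frac14\int\phi(Z(x))\frac{dx}{\cosh^2x}.
\]
For $Z_0(x)=z_0(x)\oplus z_0(-x)$ we have $\phi(Z_0)=4\ln C$, so
$\mathcal I=2S(k,m)$.

\textit{Proof of Proposition 3.} By Proposition 1 and Lemma 1(c), it suffices
to prove $\mathcal I\geq2S(k,m)$ for the residual form of a Gaussian extension.
For such a form
\[
Z(x)=(V_{XE}\cosh x+J\sinh x)/E .
\]
The matrix in brackets has positive definite Hermitian part in the strip
$|\im x|<\pi/2$, hence so does its Schur complement. The off-diagonal blocks
are proportional to $\cosh x$. So $Z$ is analytic near $x_0$, with
\begin{equation}
Z(x_0)=iJ,\qquad Z'(x_0)=iV. \label{julia}
\end{equation}
Put $Z_s=(1-s)Z_0+sZ$ and $Y=Z_s^{-1}$ for $0<s<1$. We show that $\mathcal I$
is nondecreasing in $s$. It is continuous at $s=0,1$ by dominated convergence,
so this will finish the proof.

For real $x$ we have $Y\geq Z_{s,A}^{-1}\oplus0$ and
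$Y\geq0\oplus Z_{s,B}^{-1}$. Hence
\begin{equation}
s\frac d{ds}\phi(Z_s)=\Tr YZ_0-\Tr Z_{s,A}^{-1}Z_{0,A}-\Tr Z_{s,B}^{-1}Z_{0,B}
\geq-\Tr Y\Gamma, \label{mono}
\end{equation}
where $\Gamma=Z_0(Z_{0,A}^{-1}\oplus Z_{0,B}^{-1})Z_0-Z_0$. Explicitly,
\[
\Gamma(x)=\Gamma_1(x)\oplus\Gamma_1(-x),\qquad
\Gamma_1(x)=Cr\,D(x)\begin{bmatrix}r&1\\1&r\end{bmatrix}D(x).
\]
Let $Y_1$ be the first diagonal block of $Y$. The second block is
$\overline{Y_1(-x)}$, so the two blocks contribute equally to the integral of
$\Tr Y\Gamma$. Introduce the scalar analytic function
\[
\chi(x)=\omega(x)^TY_1(x)\omega(x),\qquad\omega(x)=D(x-x_0)J_0v .
\]
For real $x$, the entrywise real part of $\omega\omega^T$ is
\[
D(x)\begin{bmatrix}k^2\sin\alpha&k\cos\frac{\alpha-\beta}2\\
k\cos\frac{\alpha-\beta}2&\sin\beta\end{bmatrix}D(x).
\]
This is a constant positive multiple of $\Gamma_1(x)$. So $\re\chi$ is a
constant positive multiple of $\Tr Y_1\Gamma_1$, and by (\ref{mono}) it remains
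to prove
\begin{equation}
\int\re\chi(x)\,\frac{dx}{\cosh^2x}\leq0. \label{goal}
\end{equation}

By (\ref{z0}) and (\ref{julia}), $Z_s(x_0)$ is block diagonal and symmetric.
Its blocks have the determinants $1+i(1-s)(k^2-1)\kappa\neq0$ and its complex
conjugate. So $Y$ is analytic near $x_0$, and $Y_1(x_0)J_0v=-iv$. Hence
$\chi(x_0)=-iv^TJ_0v$ is purely imaginary. Using $Y'=-YZ_s'Y$, (\ref{z1}) and
(\ref{julia}), we get
\[
\chi'(x_0)=-2im+i\big[2m(1-s)+s\,v^TV_1v\big]=is\,(v^TV_1v-2m).
\]
By the hypothesis on the variances, therefore,
\begin{equation}
\re\chi(x_0-i\varepsilon)\leq O(\varepsilon^2). \label{hopf}
\end{equation}

For $0<\tau<1$ put $\chi_\tau(x)=\omega(x)^TY_1(\tau x)\omega(x)$. This
function is analytic on the closed strip $0\leq\im x\leq\pi/2$. By (\ref{acc})
it grows at most like $e^{(1+\max|\xi_j|)|\re x|}$, with exponent less than
$2$. So the Poisson formula for this strip applies. On the upper edge $\omega$
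is real, whence $\re\chi_\tau\geq0$ there. Dropping the contribution of that
edge and letting $\tau\to1$, we obtain
\[
\re\chi(x_0-i\varepsilon)\geq\frac1\pi\int
\frac{\sin2\varepsilon}{\cosh2x+\cos2\varepsilon}\,\re\chi(x)\,dx .
\]
Divide by $\varepsilon$ and let $\varepsilon\to0$. By (\ref{hopf}) this gives
(\ref{goal}). $\square$

\textit{Proof of Theorem 1.} If $\det K\leq0$ or $2m\geq1+\det K$, the channel
is entanglement-breaking. Equivalently, $w^TVw\leq2\mu$ for some product
covariance matrix $V=V_A\oplus V_B$ \cite{eb}. Then $\mathcal E_K(\mu)=0$, and
Proposition 2 applies.

Otherwise put $k^2=\det K$. If $m>0$, Gaussian unitaries at the input and the
output bring the channel to $K=kI$, $\mu=mI$. Propositions 2 and 3 give
$\Esq(\Phi)\geq S(k,m+\varepsilon)$ for all small $\varepsilon>0$, hence
$\Esq(\Phi)\geq S(k,m)$. If $m=0$, then $k=1$ and squeezing makes $\mu$
arbitrarily small. The same bound then gives $\Esq(\Phi)=\infty=S(1,0)$.

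For the upper bound let $2m>|1-k^2|$. We approximate $z_0$ by functions with
finite covariance. With $\lambda=-\tanh y$ one has
$[\cosh x\cosh(x-y)]^{-1}=\ell_\lambda(t)/\cosh y$. So by (\ref{kernel}), a
term $P/\cosh(x-y)$ in $Z$ contributes $P\cosh y/\sinh^2y$ to the covariance
and $P/\sinh y$ to the commutation matrix. The second integral in (\ref{ints}),
with (\ref{z0}) and (\ref{z1}), gives
\begin{align}
\mathrm{p.v.}\int\frac{\varrho_0(y)}{\sinh y}\,dy&=J_0+(\im\kappa)uu^T,
\label{m1}\\
\int v^T\varrho_0(y)v\,\frac{\cosh y}{\sinh^2y}\,dy
&=\int\frac{(v^T\varrho_0v)'(y)}{\sinh y}\,dy=2m. \label{m2}
\end{align}
The integration by parts is legitimate since $v^T\varrho_0(y)v=O(y^2)$.

Remove the interval $|y|<\varepsilon$ from (\ref{mix}). Add an atom of mass
$|\im\kappa|\sinh\varepsilon\cdot uu^T$ at $y=\varepsilon$ or
$y=-\varepsilon$, choosing the sign which cancels the last term of (\ref{m1}).
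The commutation matrix is now $J_0+O(\varepsilon)$. Make it exactly $J_0$ by
adding $P_+e^x+P_-e^{-x}$ with real matrices $P_\pm\geq0$ of order
$\varepsilon$. Call the result $z_\varepsilon$.

The function $z_\varepsilon(x)\oplus z_\varepsilon(-x)$ corresponds to an
element of $\mathcal M(V^\varepsilon)$ for some covariance matrix
$V^\varepsilon$. By (\ref{m2}) and $u^Tv=0$, we have
$w^TV^\varepsilon w\to2mI$. By (\ref{acc}), for real $x$
\[
(1-O(\varepsilon))z_0\leq z_\varepsilon\leq(1+O(\varepsilon)e^{2|x|})z_0 ,
\]
so $\mathcal I\to2S(k,m)$ by dominated convergence. Applying this construction
with $m'<m$ in place of $m$ gives $\mathcal E_K(mI)\leq S(k,m')$. Let
$m'\to m$ and use Proposition 2.

In the remaining case $2m=|1-k^2|>0$ we have
$S(k,m)=\ln[(1+k^2)/|1-k^2|]$. This is the value of $\Esq(\Phi)$ by \cite{dp},
or by Theorem 2 below. $\square$

\textbf{Example.} For an attenuator or amplifier whose environment has mean
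photon number $\bar n$, one has $2m=|1-k^2|(2\bar n+1)$. For additive classical
noise $k=1$ and $\vartheta=\pi(1-m)$, so that
\begin{equation}
\Esq(\Phi)=-\ln\sin\frac{\pi m}2,\qquad0<m\leq1. \label{add}
\end{equation}
Compare this with the relative entropy bound $m-1-\ln m$ on the two-way
capacities \cite{plob}, and with the entanglement cost \cite{ad}. As $m\to0$
all three are $-\ln m+\mathrm{const}+o(1)$. The constant is $-1$ for the
relative entropy bound, $-\ln(\pi/2)$ for (\ref{add}), and $1-\ln4$ for the
cost. As $m\to1$, the ratio of (\ref{add}) to the relative entropy bound tends
to $\pi^2/4$. So in these two regimes no choice of squashing improves on the
bound of \cite{plob}.

\section{Multimode channels}

We number the cases as in \cite{cj}. Theorem 1 covers all of them for one mode.
Here we treat Cases 2 and 3 for any number of modes, and then degenerate
$\mu$, which includes Case 4.

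\textbf{Case 2.} Let the input and the output have $s$ modes. Let $K$ and
$\Delta_K$ be nondegenerate, and $\mathrm{rank}(\mu-\frac i2\Delta_K)=s$. Thus
the noise is in a pure state, which may be squeezed and correlated between the
modes. Put
\[
N(t)=2\mu+it\Delta_K,\qquad\Xi=K^T\Delta K\Delta^{-1},
\]
and write $|T|=(T^*T)^{1/2}$.

\begin{theorem}
In this case
\[
\Esq(\Phi)=\frac14\int_{-1}^1\ln
\frac{\det\big(I+|N(t)^{-1/2}\,\Xi\,N(t)^{1/2}|\big)}{\det(I-\Xi)}\,dt .
\]
\end{theorem}

\textit{Proof.} Take $R_A^\top K$ as the coordinates of $A$; this does not
change $\phi$. Then $J=J_A\oplus J_B$ with $J_A=-iK^T\Delta K$, $J_B=i\Delta$.
Put
\[
w=\begin{bmatrix}-I\\I\end{bmatrix},\quad
\tilde w=i\begin{bmatrix}J_A^{-1}\\J_B^{-1}\end{bmatrix},\quad
J_W=J_A+J_B=i\Delta_K,\quad\tilde J=J_A^{-1}+J_B^{-1}.
\]
In the real basis $(w,\tilde w)$ the commutation matrix is
$J_W\oplus\tilde J$. Purity of the noise means that
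$N(-t)=(1-t^2)J_WN(t)^{-1}J_W$.

First fix $t$, and let $M=N\oplus\tilde M$ in this basis. Put
$N_A=J_A^{-1}NJ_A^{-1}$ and $N_B=J_B^{-1}NJ_B^{-1}$. In the original basis
\[
M_A=\tilde J^{-1}(\tilde M+N_B)\tilde J^{-1},\qquad
M_B=\tilde J^{-1}(\tilde M+N_A)\tilde J^{-1},
\]
and $\det M=\det N\det\tilde M/|\det\tilde J|^2$. Therefore
\[
e^{\phi(M)}=\frac{\det(\tilde M+N_A)\det(\tilde M+N_B)}
{|\det\tilde J|^2\det N\det\tilde M}.
\]
For positive definite $P,\Lambda$ we have
\[
\det(I+P)\det(I+\Lambda^{1/2}P^{-1}\Lambda^{1/2})\geq\det(I+\Lambda^{1/2})^2,
\]
with equality at $P=\Lambda^{1/2}$. This is the Cauchy-Binet inequality for the
block rows $[I,P^{1/2}]$ and $[I,\Lambda^{1/2}P^{-1/2}]$. Apply it after a
congruence taking $N_A$ to $I$. It shows that $\phi$ is minimal at the
geometric mean
\[
\tilde M_0=\frac2\pi\int_0^\infty(N_A^{-1}+\tau^2N_B^{-1})^{-1}d\tau
\]
(compare the use of geometric means in \cite{lhaw}). Now $N_A^{-1}N_B$ is
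similar to $|N^{-1/2}\Xi N^{1/2}|^2$, and
$|\det(\tilde JJ_A)|=\det(I-\Xi)$. So the minimum is
\[
\phi_0(t)=2\ln\frac{\det(I+|N^{-1/2}\Xi N^{1/2}|)}{\det(I-\Xi)}.
\]
We have to prove $\Esq(\Phi)=\frac18\int\phi_0dt$.

For the lower bound we may assume $\Esq(\Phi)<\infty$. By Proposition 2 there
are $M_n\in\mathcal M(V_n)$ with $w^TV_nw\leq2\mu+o(1)$ and
$\frac12\mathcal I(M_n)\leq\Esq(\Phi)+o(1)$. For fixed $t$, (\ref{bounds})
gives
\begin{equation}
w^TM_nw\leq N+o(1),\qquad w^TJM_n^{-1}Jw\leq J_WN^{-1}J_W+o(1). \label{two}
\end{equation}
Suppose that $\phi(M_n(t))$ is bounded along a subsequence. The eigenvalues of
$(M_{n,A}\oplus M_{n,B})^{-1}M_n$ are at most $2$ and have product $e^{-\phi}$,
so they are bounded away from zero. Then (\ref{two}) bounds $M_{n,A}$,
$M_{n,B}$ and their inverses. Hence $M_n(t)$ has a positive definite limit
point $M$. In the basis $(w,\tilde w)$, (\ref{two}) says that the first block
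of $M$ is at most $N$, while the Schur complement of the second block is at
least $N$. So $M=N\oplus\tilde M$. Thus
$\liminf\phi(M_n(t))\geq\phi_0(t)$ for every $t$, and Fatou's lemma gives the
lower bound.

For the upper bound, purity shows that
$(1-t^2)(N_A^{-1}+\tau^2N_B^{-1})$ is affine in $t$. It is positive definite
for $|t|<1$. By simultaneous diagonalization, $(N_A^{-1}+\tau^2N_B^{-1})^{-1}$
is a finite sum of functions $\ell_\lambda(t)$ with positive semidefinite
coefficients. Hence $\tilde M_0=\int\ell_\lambda d\varrho$ for a positive
matrix measure of total mass $\tilde M_0(0)$, which can be taken symmetric as
in Definition 2.

Approximate $\varrho$ weakly by symmetric finite sums of atoms at nonzero
points. For each such measure $\varrho'$ write
$\tilde J+\int\lambda^{-1}d\varrho'=P-\bar P$ with $P\geq0$, which is possible
because this matrix is Hermitian and purely imaginary. Add the atoms
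$\varepsilon P$ at $-\varepsilon$ and $\varepsilon\bar P$ at $\varepsilon$,
with $\varepsilon$ so small that their masses also tend to zero. The
commutation matrix becomes $\tilde J$. By (\ref{kernel}) we obtain functions
$N\oplus\tilde M_n\in\mathcal M(2\mu\oplus\tilde V_n)$ with
$\tilde M_n\to\tilde M_0$ pointwise. Since $(1-t^2)/2\leq\ell_\lambda\leq2$,
dominated convergence gives $\mathcal E_K(\mu)\leq\frac18\int\phi_0dt$. It
remains to apply Proposition 2. $\square$

\textbf{Case 3.} Let $\Delta_K=0$ and $\mu>0$, and let $m_j$ be the symplectic
eigenvalues of $\mu$. Up to Gaussian unitaries and unused input modes, the
channel is a product of one-mode additive noise channels with variances $m_j$.
The squashed entanglement of states is additive, and $\mathcal E_K$ is
subadditive under direct sums. So Proposition 2 and the proof of Theorem 1 give
\[
\Esq(\Phi)=-\sum_j\ln\sin\Big(\frac\pi2\min\{m_j,1\}\Big).
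\]

Finally, the CJ form of a Gaussian channel is given by a bounded operator if
and only if $\mu$ is nondegenerate \cite{cj}. This condition has the following
entropic meaning.

\begin{proposition}
The squashed entanglement of a Gaussian channel is finite if and only if its CJ
form is given by a bounded operator.
\end{proposition}

\textit{Proof.} Let $\mu z=0$, $z\neq0$; then $\Delta_Kz=0$. Choose $z'$ with
$z^T\Delta z'=1$, so that also $(Kz)^T\Delta Kz'=1$. Restrict the output to the
mode spanned by $z,z'$ and the input to the mode spanned by $Kz,Kz'$. This
gives a one-mode channel with $k=1$, $m=0$. Its squashed entanglement is
infinite by Theorem 1, and it does not exceed $\Esq(\Phi)$.

Let $\mu>0$. Complete $w$ to a real basis $(w,w')$ and put
\[
V=\begin{bmatrix}2\mu&P\\P^T&nI\end{bmatrix}.
\]
The kernel of $2\mu+i\Delta_K$ meets its complex conjugate only in $0$. Hence
there is a real matrix $P$ such that the columns of $P+w^TJw'$ are orthogonal
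to this kernel. Then $V+J\geq0$ for large $n$, and
$\Esq(\Phi)\leq\mathcal E(V)<\infty$ by Proposition 2. $\square$

\end{document}
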